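\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\F}{\overline F_\beta}
\newcommand{\Hb}{\overline H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ii}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Var}{Var}

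\begin{document}

\title[Disordered SOS wetting at every temperature]{The Wetting Point of the Disordered Two-Dimensional Solid-on-Solid Model at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Solid-On-Solid (SOS) interface on $\Z^2$ above a hard wall. A contact at $x$ is rewarded by $h+\alpha\omega_x-\lambda(\alpha)$, where the $\omega_x$ are i.i.d.\ and $\lambda(\alpha)=\log\E e^{\alpha\omega_0}$. For large inverse temperature $\beta$, Lacoin located the homogeneous wetting point, and Choi showed that disorder changes neither this point nor the leading behavior of the free energy.

We remove the restriction on the temperature. For every $\beta>0$ and every $\alpha\ge0$, the quenched and homogeneous critical points satisfy
\[
h_c(\beta,\alpha)=h_w(\beta)=-\log\bigl(1-e^{-4\beta}\bigr).
\]
Thus Chalker's lower bound of 1982 is exact also in the rough phase. With $u=h-h_w(\beta)$, the quenched and homogeneous excess free energies are related by
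\[
\F(\alpha,u)=\F\bigl(u-o(u)\bigr)=\F(u)+o(u^3),\qquad u\to0+.
\]
Both lie between $u^{\nu+o(1)}$ and $Cu^3$, where $\nu<320$ is an explicit function of the effective variance of the free interface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Wetting in the SOS model}
The SOS model describes an interface by a function $\phi:\Z^2\to\Z$ whose energy is the sum of the absolute values of its gradients. The interface is rigid at low temperature and rough at high temperature \cite{FS}. A hard wall pushes it away, and a reward $h$ for each contact pulls it back. The wetting point $h_w(\beta)$ is the value of $h$ beyond which contacts have positive density. Chalker \cite{Cha} proved that it is finite and that, for all $\beta>0$,
\begin{equation}\label{eq:h0}
h_w(\beta)\ge h_0:=-\log\bigl(1-e^{-4\beta}\bigr).
\end{equation}
At $h=h_0$, the reward of an isolated contact exactly compensates for the heights which the wall forbids at that site.

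\subsection{Disorder and fluctuations}
When the reward is random, one asks whether the critical point moves and whether the critical behavior changes. The two answers can differ. In the SOS pinning model, which has no hard wall, disorder changes the critical behavior and leaves the critical point in place \cite{L3}.

In the rough phase, thermal fluctuations alone might move the critical point away from $h_0$. The renormalization analysis of Br\'ezin, Halperin and Leibler \cite{BHL} predicts that critical wetting is governed by a dimensionless measure of these fluctuations, denoted here by $\tau$. The critical exponent should vary with $\tau$, and the critical point should be displaced once $\tau>2$. One therefore expects equality in \eqref{eq:h0} to depend on a numerical property of the lattice.

\subsection{Previous results and our contribution}
Lacoin \cite{L1} proved that $h_w(\beta)=h_0$ when the Peierls sum over contours converges, which requires $\beta\ge\log2$. For large $\beta$ he also found the sharp asymptotics, of order $u^3$, of the excess free energy at $h_0+u$. The layering transitions and the height of the critical interface were then described in \cite{L2} and \cite{CGL}, again for large $\beta$. The closest work to ours is that of Choi \cite{Choi}. It shows, for large $\beta$, that the quenched critical point is $h_0$ and that the quenched and homogeneous free energies differ by $o(u^3)$.

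We prove both of these statements for all $\beta>0$, the second in a stronger form. To our knowledge, the identity $h_w(\beta)=h_0$ is new outside the Peierls regime even without disorder. The proof uses no contour expansion.

Several ingredients come from earlier work. The removal of the hard wall is due to Lacoin \cite{L1}. Our correlation inequalities are those of Regev and Stephens-Davidowitz \cite{RSD}, applied to height functions and to Gaussian mixtures as in \cite{AHPS}. A Gaussian scaling limit for the discrete Gaussian model throughout its rough phase is proved in the preprint \cite{OAI}, using a variance defined on free boxes and folded test functions. Section~\ref{sec:peak} has the same outline. It is carried out here for the SOS model in infinite volume, and it uses no result of \cite{OAI}. Section~\ref{sec:hom} uses the chessboard method of \cite{FILS}, and Section~\ref{sec:dis} uses size-biasing of the disorder, a standard device for directed polymers.

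\subsection{Organization of the paper}
Section~\ref{sec:model} states the result and explains the strategy. Section~\ref{sec:prel} collects the tools. Section~\ref{sec:peak} estimates the high peaks of the free interface, and Section~\ref{sec:hom} turns these estimates into a lower bound on the homogeneous free energy. Section~\ref{sec:dis} treats the disorder and completes the proof.

\section{Model and main result}\label{sec:model}

\subsection{The disordered wetting model}
Fix $\beta>0$, and let $\ii{a,b}=[a,b]\cap\Z$ and $\Lambda_N=\ii{1,N}^2$. For a finite $\Lambda\subset\Z^2$, extend $\phi\in\Z^\Lambda$ by zero and set
\[
\mathcal H_\Lambda(\phi)=\sum_{\{x,y\}:\,x\sim y}|\phi(x)-\phi(y)|,\qquad
\mathcal Z_\Lambda=\sum_{\phi\in\Z^\Lambda}e^{-\beta\mathcal H_\Lambda(\phi)}.
\]
Expectation under the corresponding SOS measure is denoted by $\mathbf E_\Lambda$.

Let $(\omega_x)$ be i.i.d.\ and centered, with law $\P$, and let $\lambda(\alpha)=\log\E e^{\alpha\omega_0}$. We fix $\alpha\ge0$ and assume only that $\lambda(2\alpha)<\infty$. The weights $\xi_x=e^{\alpha\omega_x-\lambda(\alpha)}$ then have mean one and finite variance. With $\delta_x=\mathbf 1_{\{\phi(x)=0\}}$ and $h=h_0+u$, define
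\[
\mathcal Z^{+,u,\omega}_\Lambda=\sum_{\phi\in\Z_+^\Lambda}e^{-\beta\mathcal H_\Lambda(\phi)}\prod_{x\in\Lambda}\bigl(e^{h}\xi_x\bigr)^{\delta_x},\qquad
\F(\alpha,u)=\lim_{N\to\infty}\frac1{N^2}\,\E\log\frac{\mathcal Z^{+,u,\omega}_{\Lambda_N}}{\mathcal Z_{\Lambda_N}}.
\]
The limit exists by superadditivity, and it is the quenched excess free energy of \cite{Choi}. It is convex and non-decreasing in $u$. For $\alpha=0$ we write $\mathcal Z^{+,u}_\Lambda$ and $\F(u)$. Jensen's inequality gives $\F(\alpha,u)\le\F(u)$. The critical points are
\[
h_c(\beta,\alpha)=h_0+\inf\{u:\F(\alpha,u)>0\},\qquad h_w(\beta)=h_c(\beta,0).
\]
Constants $c,C>0$ may depend on $\beta$ and on the law of $\xi_0$, and may change from line to line.

\subsection{Main result}
Let $\mu$ be the infinite-volume SOS gradient measure with free boundary conditions. We show in Section~\ref{sec:peak} that there is $g=g(\beta)\in[0,7/(5\beta^2)]$ such that
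\begin{equation}\label{eq:logvar}
\mu\bigl[(\phi(x)-\phi(0))^2\bigr]=\Bigl(\frac g\pi+o(1)\Bigr)\log|x|,\qquad |x|\to\infty.
\end{equation}
Set
\begin{equation}\label{eq:nu}
\tau=\frac{4\beta^2g}{\pi}\le\frac{28}{5\pi}<2,\qquad
\nu=\begin{cases}12/(4-3\tau),&\tau\le8/9,\\[2pt] 2/(\sqrt2-\sqrt\tau)^2,&\tau>8/9.\end{cases}
\end{equation}
The bound on $\tau$ gives $3\le\nu<320$.

\begin{theorem}\label{thm:main}
For every $\beta>0$ and every $\alpha\ge0$ with $\lambda(2\alpha)<\infty$, the following hold.
\begin{enumerate}
\item[(i)] $h_c(\beta,\alpha)=h_w(\beta)=-\log(1-e^{-4\beta})$.
\item[(ii)] There is a function $\eps(u)$, tending to $0$ as $u\to0+$, such that
\[
\F\bigl((1-\eps(u))u\bigr)\le\F(\alpha,u)\le\F(u).
\]
In particular, $\F(\alpha,u)=\F(u)+o(u^3)$.
\item[(iii)] $u^{\nu+o(1)}\le\F(\alpha,u)\le Cu^3$ as $u\to0+$.
\end{enumerate}
\end{theorem}

\begin{remark}
For large $\beta$, parts (i) and (ii), together with the asymptotics of $\F(u)$ in \cite{L1}, give back the main theorem of \cite{Choi}. The first statement in (ii) is informative even when $\F(u)$ is much smaller than $u^3$. For instance, it implies that the upper and lower critical exponents do not depend on $\alpha$. Part (iii) shows that the exponent equals $3$ whenever $g=0$, and that the transition is never of first order.
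\end{remark}

\subsection{Proof strategy and technical difficulties}
Once the wall is removed, each site at or below level $0$ earns $u$, and each adjacent pair of such sites pays a penalty of order one. We hold the interface at height $a\log L/(4\beta)$ on the scale $L$, at a cost of $L^{-2+o(1)}$ per site. We choose $a$ so that pairs of contacts have density at most $L^{-2+o(1)}$. This strategy wins for every $u>0$ if single contacts are more frequent than $L^{-2}$ by a power of $L$.

To decide this, we need the exponential moments of the height to leading order, and an upper bound alone does not suffice. Subadditivity gives a Gaussian upper bound with coefficient $g$. Reflection positivity gives a lower bound with the same coefficient. Single contacts then turn out to be frequent enough when $\tau<2$, and a computation on one plaquette proves this inequality.

The effect of the disorder is controlled by how much it reveals about the positions of the contacts, when it is size-biased at the contacts. The polynomial lower bound on $\F(u)$ implies that contact pairs come in clusters of bounded mean size. Such a cluster changes the law of the disorder by a bounded relative entropy, and this is too little to locate it.

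\subsection{Further questions}
The exponent \eqref{eq:nu} is what the heuristic method of \cite{BHL} yields for an attraction $e^{-4\beta\phi}$ and a repulsion $e^{-6\beta\phi}$. We expect that $\F(u)=u^{\nu+o(1)}$, but we do not prove the matching upper bound when $g>0$. By convexity, (ii) gives $\F(\alpha,u)/\F(u)\to1$ whenever $\F(2u)=O(\F(u))$. This doubling bound holds for large $\beta$ by \cite{L1}, and we leave it open in general.

\section{Preliminaries}\label{sec:prel}

\subsection{Alternative representation and wall penalty}
For a finite $A\subset\Z^2$, let $E(A)$ be the set of edges with both ends in $A$, and let $\Hb(A)=\log\sum_{\psi\in\Z_+^A}e^{-\beta\mathcal H_A(\psi)}-h_0|A|$.

\begin{lemma}[Adapted from {\cite[Lemmas 3.1 and 3.2]{L1}}]\label{lem:wall}
With $A=\{x\in\Lambda:\phi(x)\le0\}$,
\begin{equation}\label{eq:rep}
\cW_\Lambda(u):=\mathcal Z_\Lambda^{+,u}/\mathcal Z_\Lambda=\mathbf E_\Lambda\bigl[e^{u|A|-\Hb(A)}\bigr].
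\end{equation}
Under the SOS measure tilted by this weight, $\max(\phi,0)$ has the homogeneous wetting law. Moreover, for some $c_1,c_2>0$ and all finite $A$,
\begin{equation}\label{eq:pen}
c_1|E(A)|\le\Hb(A)\le c_2|E(A)|.
\end{equation}
\end{lemma}

\begin{proof}
We have $\mathcal H_\Lambda(\phi)=\mathcal H_\Lambda(\phi_+)+\mathcal H_A(\phi_-)$, and summing over $\phi_-$ proves the first two assertions.

The function $\Hb$ is superadditive over disjoint sets and additive over connected components. It vanishes on singletons, and on an edge it equals $\log\frac{1-e^{-8\beta}}{1-e^{-6\beta}}>0$. Since $E(A)$ contains a matching of size at least $|E(A)|/4$, the lower bound follows. Keeping only the edge to the left of each site gives $\Hb(A)\le|A|\log\coth(\beta/2)$. Finally, $|A|\le2|E(A)|$ for a connected set other than a singleton.
\end{proof}

In particular $\F(u)\le0$ for $u\le0$, which is \eqref{eq:h0}.

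\subsection{A comparison inequality for lattices}
We use the FKG inequality in the following form \cite{FKG,KR}. If a probability measure on a finite product of subsets of $\R$ has a log-supermodular density with respect to a product measure, then increasing functions are positively correlated.

Give a lattice $\cL\subset\R^d$, not necessarily of full rank, the probability proportional to $e^{-\beta\|\zeta\|_1}$. For $j\in\R^d$, let $\Psi_\cL(j)$ be the logarithm of the mean of $e^{j\cdot\zeta}$, and let $V_\cL(j)$ be the mean of $(j\cdot\zeta)^2$. Note that $\Psi_\cL$ is even, and is finite and smooth for $\|j\|_\infty<\beta$.

\begin{lemma}[After \cite{RSD,AHPS}]\label{lem:lattice}
If $\cL\subset\cM$ are lattices, then
\[
\tfrac12V_\cL(j)\le\Psi_\cL(j)\le\Psi_\cM(j),\qquad V_\cL(j)\le V_\cM(j).
\]
\end{lemma}

\begin{proof}
First give $\cM$ the Gaussian weights $\exp(-\sum_ic_i\zeta_i^2)$, with $c\in(0,\infty)^d$. Denote the partition function by $Z_\cM(c)$ and the Laplace transform by $\mathsf M_{\cM,c}$. Take two independent samples and set $\zeta^\pm=\zeta\pm\zeta'$. Given their common class modulo $2\cM$, the vectors $\zeta^+$ and $\zeta^-$ are i.i.d. Hence
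\begin{equation}\label{eq:dup}
\mathrm E[f(\zeta^+)f(\zeta^-)]\ge\mathrm E[f(\zeta^+)]^2\qquad\text{for real }f.
\end{equation}
Taking $f(\zeta)=e^{j\cdot\zeta}$ gives $\mathsf M_{\cM,c}(2j)\ge\mathsf M_{\cM,c}(j)^4$. By iteration, $\log\mathsf M_{\cM,c}(j)\ge\frac12\mathrm E[(j\cdot\zeta)^2]$. The same holds for $\cL$.

If $F$ is one of the functions $\cosh(a\cdot\zeta)$, $(a\cdot\zeta)^2$ and $-\cos(a\cdot\zeta)$, then $F(\zeta)-F(\zeta')=f(\zeta^+)f(\zeta^-)$ for a real $f$. By \eqref{eq:dup}, any two such functions have non-negative covariance. On $\cM$, the indicator of $\cL$ is an average of functions $\cos(a\cdot\zeta)$, obtained from the characters of $\cM/\cL$. Therefore:
\begin{itemize}
\item $\mathsf M_{\cL,c}(j)\le\mathsf M_{\cM,c}(j)$, and the right-hand side decreases in $c$;
\item $Z_\cL(c)/Z_\cM(c)$ increases in $c$;
\item $Z_\cM(c)$ is log-supermodular.
\end{itemize}

Now $e^{-\beta|t|}=\int e^{-ct^2}\vartheta(dc)$ for a probability measure $\vartheta$ on $(0,\infty)$. So the measure on $\cL$ is a mixture of Gaussian ones, with mixing law $\vartheta_\cL\propto Z_\cL(c)\,\vartheta^{\otimes d}(dc)$. Jensen's inequality gives $\Psi_\cL\ge\frac12V_\cL$. By FKG, $\vartheta_\cL$ stochastically dominates $\vartheta_\cM$, so
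\[
e^{\Psi_\cL(j)}\le\int\mathsf M_{\cM,c}(j)\,\vartheta_\cL(dc)\le\int\mathsf M_{\cM,c}(j)\,\vartheta_\cM(dc)=e^{\Psi_\cM(j)}.
\]
Expanding at $j=0$ gives the comparison of variances.
\end{proof}

\subsection{The free gradient measure}
Orient the edges of $\Z^2$ upwards and to the right. A \emph{current} is a real function $j$ on the edges, and we put $X(j)=\sum_ej_e\nabla_e\phi$. For a finite set of edges $G$, the gradients of integer height functions form a lattice $\cL_G\subset\Z^G$. Its measure $\mu_G$ is the SOS measure on $G$ with free boundary conditions. We write $\Psi_G(j)$ and $V_G(j)$ for the associated quantities, with $j$ restricted to $G$.

If $G$ is the disjoint union of edge sets $G_i$, then $\cL_G\subset\bigoplus_i\cL_{G_i}$. Lemma~\ref{lem:lattice} gives
\begin{equation}\label{eq:sub}
\Psi_G(j)\le\sum_i\Psi_{G_i}(j),\qquad V_G(j)\le\sum_iV_{G_i}(j).
\end{equation}
In particular $V_G(j)\le C\|j\|_2^2$. Also, $\Psi_G(j)$ and $V_G(j)$ decrease as $G$ grows beyond the support of $j$. For infinite $G$ and finitely supported $j$, we define them as the limits along finite subsets.

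Convergence of Laplace transforms shows that $\mu_G$ converges, as $G$ increases to the whole lattice, to a gradient Gibbs measure $\mu$. It is invariant under lattice symmetries and under $\phi\mapsto-\phi$. We write $\Psi$ and $V$ for its Laplace exponent and variance, and extend $X$ by continuity to a map $\ell^2\to L^2(\mu)$.

A \emph{mirror} is a horizontal, vertical or diagonal line through lattice points. No edge crosses a mirror. Let $\theta$ be the reflection in a mirror, and let $G$ be finite, connected and $\theta$-invariant. Measure heights from a vertex of the mirror. Given the heights on the mirror, the two sides are independent and have reflected laws. Hence
\begin{equation}\label{eq:RP}
\mu_G\bigl[F\cdot(F\circ\theta)\bigr]\ge\mu_G[F]^2
\end{equation}
for square-integrable functions $F$ of the heights in one closed half-plane. This passes to $\mu$ for bounded local $F$.

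Let $R\subset G$ lie in such a half-plane, and let $j=\nabla\eta$ vanish on the edges of $R$ contained in the mirror. Applying \eqref{eq:RP} to $X(j\mathbf 1_R)$ gives
\begin{align}
V_G(j\mathbf 1_{R\cup\theta R})&\le2V_G(j\mathbf 1_R)&&\text{if }\eta\circ\theta=\text{const}-\eta,\label{eq:odd}\\
V_G(j\mathbf 1_{R\cup\theta R})&\ge2V_G(j\mathbf 1_R)&&\text{if }\eta\circ\theta=\eta.\label{eq:even}
\end{align}
These inequalities also hold in a $\theta$-invariant infinite strip, by symmetric exhaustion.

\section{Peak estimates at every temperature}\label{sec:peak}

\subsection{The effective variance}
A \emph{rectangle} is the edge set induced by a rectangle whose sides are parallel to the axes or to the diagonals. Its area $|R|$ is half its number of edges. For a periodic current $j$, the limit
\[
v(j)=\lim V_R(j)/|R|
\]
exists as both sides of $R$ tend to infinity. To see this, pack a large rectangle with translates of a fixed one $R_0$ by periods of $j$, and apply \eqref{eq:sub} with the leftover edges taken singly. This gives $\limsup V_R(j)/|R|\le V_{R_0}(j)/|R_0|+o(1)$, where the error vanishes as both sides of $R_0$ grow.

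The function $v$ is a quadratic form and is invariant under lattice symmetries. We define
\[
g=v(\nabla x_1).
\]
By symmetry, $v(\nabla(p\cdot x))=g|p|^2$ for $p\in\R^2$.

\begin{lemma}\label{lem:g}
For every $\beta>0$, we have $g\le7/(5\beta^2)$.
\end{lemma}

\begin{proof}
The black plaquettes of a checkerboard partition the edges, and each has area $2$. So $g\le\frac12V_\square(\nabla x_1)$, where $\square$ is one plaquette. The increments $\zeta_1,\dots,\zeta_4$ around it are exchangeable and sum to zero. Hence
\[
V_\square(\nabla x_1)=\mu_\square[(\zeta_1-\zeta_3)^2]=\tfrac83\,\mu_\square[\zeta_1^2].
\]
Apply Lemma~\ref{lem:lattice} with $\cM=m^{-1}\cL_\square$ and let $m\to\infty$. This bounds $\mu_\square[\zeta_1^2]$ by its value for real increments. The threefold convolution of $e^{-|t|}$ is proportional to $(3+3|t|+t^2)e^{-|t|}$. That value is therefore
\[
\frac1{\beta^2}\,\frac{\int_0^\infty t^2(3+3t+t^2)e^{-2t}\,dt}{\int_0^\infty(3+3t+t^2)e^{-2t}\,dt}
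=\frac1{\beta^2}\cdot\frac{21/8}{5/2}=\frac{21}{20\beta^2}.
\]
Finally, $\frac12\cdot\frac83\cdot\frac{21}{20}=\frac75$.
\end{proof}

\subsection{A Gaussian upper bound}
Let $\|\partial j\|_2^2$ be the sum of $(j_e-j_{e'})^2$ over unordered pairs of edges that differ by a unit translation.

\begin{proposition}\label{prop:upper}
For $\eps>0$ and $b<\beta$ there is $C=C(\eps,b)$ such that, for all $j\in\ell^2$ with $\|j\|_\infty\le b$,
\begin{equation}\label{eq:upper}
\tfrac12V(j)\le\Psi(j)\le\frac{g+\eps}2\|j\|_2^2+C\bigl(\|\partial j\|_2^2+\|j\|_4^4\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $G$ consist of the $2r^2$ edges starting in $\Lambda_r$. Translates of $G$ partition the edges of $\Z^2$. Fix $r$ so large that $V_G(p)\le(g+\eps/2)\|p\|^2_{\ell^2(G)}$ for all translation-invariant currents $p$.

On $G$, write $j=p+j'$, where $p$ is the orthogonal projection of $j$ onto these currents. For $\gamma>0$,
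\[
V_G(j)\le(1+\gamma)V_G(p)+C(1+\gamma^{-1})\|j'\|_{\ell^2(G)}^2.
\]
The Poincar\'e inequality bounds $\|j'\|^2_{\ell^2(G)}$ by $C_r$ times the part of $\|\partial j\|_2^2$ internal to $G$. Since $\Psi_G$ is smooth and even, $\Psi_G(j)\le\frac12V_G(j)+C\|j\|_{\ell^4(G)}^4$. Taking $\gamma$ small and summing by \eqref{eq:sub} proves the upper bound for finitely supported $j$.

The lower bound comes from Lemma~\ref{lem:lattice}. Both bounds extend to $\ell^2$ by truncation, because the upper bound for a slightly larger multiple of $j$ gives uniform integrability.
\end{proof}

\subsection{A matching lower bound}
For even $\ell$, consider the pyramid
\[
\eta_\ell(x)=\bigl(\ell-2\max\{|x_1-\ell/2|,|x_2-\ell/2|\}\bigr)_+.
\]
It satisfies $\|\nabla\eta_\ell\|_2^2=4\ell^2$ and $\|\partial\nabla\eta_\ell\|_2^2=O(\ell)$.

\begin{proposition}\label{prop:pyr}
For every even $\ell$, we have $V(\nabla\eta_\ell)\ge4g\ell^2$.
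\end{proposition}

\begin{proof}
Let $T(s)=\operatorname{dist}(s,2\ell\Z)$ and $j^\pm=\nabla[T(x_1\pm x_2)]$.

\medskip\noindent\emph{Step 1: A diagonal wave.} We show that $v(j^+)\ge2g$. Let $S$ be the strip $\{|x_1-x_2|\le m\}$, and let $D[a,b]$ be its part with $a\le x_1+x_2\le b$. The area of $D[a,b]$ is $m(b-a)$. Let $p=\nabla(x_1+x_2)$, so that $v(p)=2g$. Given $\eps>0$, for all large $m$ we have $V_{D[a,b]}(p)\ge(2g-\eps)m(b-a)$ whenever $b-a\ge m$. Define
\[
\mathsf a_K(n)=V_{D[-K,n+K]}\bigl(p\mathbf 1_{D[0,n]}\bigr).
\]
Apply \eqref{eq:odd} with the mirror $x_1+x_2=n$, and then shrink the domain. This gives $\mathsf a_K(2n)\le2\mathsf a_K(n)$.

Adding the current $p$ on the two margins changes $\sqrt{\mathsf a_K(n)}$ by at most $C\sqrt{Km}$. Therefore
\[
\mathsf a_K(\ell)\ge\limsup_{k\to\infty}2^{-k}\mathsf a_K(2^k\ell)\ge(2g-\eps)m\ell.
\]
Letting $K\to\infty$ gives $V_S(p\mathbf 1_{D[0,\ell]})\ge(2g-\eps)m\ell$.

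Now $j^+=p$ on $D[0,\ell]$, and $T$ is even about each multiple of $\ell$. Using \eqref{eq:even} $k$ times in $S$, we obtain
\[
V_{D[0,2^k\ell]}(j^+)\ge V_S\bigl(j^+\mathbf 1_{D[0,2^k\ell]}\bigr)\ge(2g-\eps)m2^k\ell.
\]
Let $k,m\to\infty$ and then $\eps\to0$.

\medskip\noindent\emph{Step 2: Two waves.} By symmetry $v(j^-)=v(j^+)$. Translation by $(\ell/2,-\ell/2)$ fixes $j^+$ and reverses $j^-$, so these currents are orthogonal for $v$. Hence
\[
v(\nabla\eta)\ge4g,\qquad\text{where }\eta(x)=T(x_1+x_2)-T(x_1-x_2).
\]

\noindent\emph{Step 3: One cell.} The function $\eta$ is odd across each of the lines $x_i\in\ell\Z$, and it equals $\eta_\ell$ on $\ii{0,\ell}^2$. For multiples $n,n'$ of $\ell$, let $\mathsf b_K(n,n')$ be the variance of the current $\nabla\eta$ restricted to $\ii{0,n}\times\ii{0,n'}$, computed in the domain $\ii{-K,n+K}\times\ii{-K,n'+K}$.

As in Step~1, \eqref{eq:odd} shows that doubling $n$ or $n'$ at most doubles $\mathsf b_K$. The margin contains $O(Kn)$ edges when $n=n'\ge K$, so it does not affect the leading order. Thus
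\[
\mathsf b_K(\ell,\ell)\ge\lim_{k\to\infty}4^{-k}\mathsf b_K(2^k\ell,2^k\ell)=\ell^2v(\nabla\eta)\ge4g\ell^2.
\]
Letting $K\to\infty$ finishes the proof.
\end{proof}

We translate these bounds into Fourier space. Integrals are over $[-\pi,\pi]^2$ with normalized Lebesgue measure, and $\sigma(k)=4\sin^2(k_1/2)+4\sin^2(k_2/2)$. For finitely supported $\eta$, apply \eqref{eq:upper} to $t\nabla\eta$ and let $t\to0$. This gives
\[
V(\nabla\eta)\le\int|\hat\eta|^2\sigma\,(g+\eps+C_\eps\sigma).
\]
Since $X(\nabla\eta)=-\sum_x\eta(x)\Delta\phi(x)$, the spectral measure of the stationary field $\Delta\phi$ has a density $\sigma\kappa$, and
\begin{equation}\label{eq:kappa}
V(\nabla\eta)=\int|\hat\eta|^2\sigma\kappa,\qquad0\le\kappa\le g+\eps+C_\eps\sigma\quad\text{a.e., for every }\eps>0.
\end{equation}
Proposition~\ref{prop:pyr} says that $\int|\hat\eta_\ell|^2\sigma(\kappa-g)\ge0$. Hence
\[
\int|\hat\eta_\ell|^2\sigma|\kappa-g|\le2\int|\hat\eta_\ell|^2\sigma(\kappa-g)_+\le8\eps\ell^2+C_\eps\ell.
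\]
For $|k|\le1/\ell$ we have $|\hat\eta_\ell(k)|\ge c\ell^3$, because $\eta_\ell\ge0$ is supported within distance $\ell/\sqrt2$ of a point. So the integral of $|\kappa-g|/\sigma$ over $\{1/(2\ell)\le|k|\le1/\ell\}$ tends to zero. Summing over dyadic $\ell$ gives
\begin{equation}\label{eq:kg}
\int_{|k|\ge1/L}\frac{|\kappa-g|}\sigma=o(\log L),\qquad\text{while}\qquad\int_{|k|\ge1/L}\frac1\sigma=\frac{\log L}{2\pi}+O(1).
\end{equation}

Let $f$ be finitely supported with zero sum. Write $\sum_xf(x)\phi(x)=X(j)$ for a finitely supported $j$, and let $j_f$ be the orthogonal projection of $j$ onto the closure of the finitely supported gradients. The orthogonal complement is the closed span of the circulations around plaquettes, on which $X$ vanishes. Therefore
\begin{equation}\label{eq:jf}
X(j_f)=\sum_xf(x)\phi(x),\qquad|\hat\jmath_f|^2=\frac{|\hat f|^2}\sigma,\qquad V(j_f)=\int\frac{|\hat f|^2\kappa}\sigma.
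\end{equation}
Take $f=\mathbf 1_{\{x\}}-\mathbf 1_{\{0\}}$. The frequencies $|k|\le1/|x|$ contribute $O(1)$. The standard estimate $\int|\hat f|^2/\sigma\sim\pi^{-1}\log|x|$ and \eqref{eq:kg} then prove \eqref{eq:logvar}.

Since $\sigma^{-1/2}\in L^{4/3}$, the H\"older and Hausdorff--Young inequalities also give
\begin{equation}\label{eq:norms}
\|\partial j_f\|_2=\|f\|_2,\qquad\|j_f\|_4\le C\|f\|_1,\qquad\|j_f\|_\infty\le C\|f\|_{4/3}.
\end{equation}

\subsection{High-level peak estimates}
Let $B=\ii{0,L}^2$, let $\bar\phi$ be the average of $\phi$ over $B$, and put $Y_x=\phi(x)-\bar\phi$.

\begin{proposition}\label{prop:peak}
Fix $a\ge2\tau$ and $s\in[0,3/2]$, and let $n=a\log L/(4\beta)$. As $L\to\infty$, uniformly over neighbors $x,y\in B$,
\begin{align}
\mu(Y_x\ge n)&\ge L^{\tau-a-o(1)},\label{eq:one}\\
\mu(Y_x\ge n-1,\ Y_y\ge n-1)&\le L^{\tau s^2-sa+o(1)}.\label{eq:two}
\end{align}
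Moreover, $\mu[Y_x^2]=(g/2\pi+o(1))\log L$.
\end{proposition}

\begin{proof}
\emph{Step 1: Exponential moments.} Let $I$ be $\{x\}$ or $\{x,y\}$, and let $P\in\{4,6\}$ be the number of edges leaving $I$. Write $Y_I$ for the average of $Y$ over $I$. Prolong each of the $P$ edges to a straight ray $z_0,z_1,\dots,z_r$ with $z_0\in I$. Along each ray,
\[
\phi(z_0)-\frac1r\sum_{i=1}^r\phi(z_i)=\sum_{i=0}^{r-1}\Bigl(1-\frac ir\Bigr)\bigl(\phi(z_i)-\phi(z_{i+1})\bigr).
\]
Averaging over the rays gives $Y_I=X(j_0+j_f)$. Here $j_0$ is supported on the rays and $\|j_0\|_\infty\le1/P$. Also $f=f_r-\upsilon$, where $f_r$ is the uniform probability on the $Pr$ ray vertices outside $I$, and $\upsilon$ is the uniform probability on $B$.

By \eqref{eq:norms}, $\|j_f\|_\infty\le C(r^{-1/4}+L^{-1/2})$. Given $|t|<P\beta$, we can therefore fix $r$ and $b<\beta$ such that $\|t(j_0+j_f)\|_\infty\le b$ for all large $L$. The norms $\|\partial(j_0+j_f)\|_2$ and $\|j_0+j_f\|_4$ remain bounded. Since $|\hat f(k)|\le CL|k|$ and $|\hat\upsilon(k)|\le C/(L|k|)$, we have $\|j_f\|_2^2\le\frac1{2\pi}\log L+C$. Proposition~\ref{prop:upper} and the definition of $\tau$ now give
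\begin{equation}\label{eq:mgf}
\mu\bigl[e^{4\beta sY_I}\bigr]\le L^{\tau s^2+o(1)},\qquad|s|<P/4.
\end{equation}
For $P=6$, Markov's inequality proves \eqref{eq:two} when $s<3/2$. The endpoint follows by continuity in $s$.

By \eqref{eq:jf}, $\mu[Y_x^2]=\int|e^{ik\cdot x}-\hat\upsilon|^2\kappa/\sigma$. The same bounds on Fourier transforms, with \eqref{eq:kg}, show that this equals $(g/2\pi+o(1))\log L$. By the lower bound in \eqref{eq:upper}, equality therefore holds in \eqref{eq:mgf} for $I=\{x\}$.

\medskip\noindent\emph{Step 2: Tilting and adding a spike.} Put $\widetilde Y=4\beta Y_x/\log L$. We have shown that $\mu[L^{s\widetilde Y}]=L^{\tau s^2+o(1)}$ for $|s|<1$. Under $\mu$ tilted by $L^{s\widetilde Y}$, the exponential Chebyshev inequality shows that $\widetilde Y\to2\tau s$ in probability. For $0<s<1$ and $\gamma>0$ it follows that
\[
\mu\bigl(|\widetilde Y-2\tau s|\le\gamma\bigr)\ge L^{-\tau s^2-s\gamma-o(1)}.
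\]
Taking $s$ close to $1$, we obtain $\mu(\widetilde Y\ge2\tau-2\gamma)\ge L^{-\tau-\gamma-o(1)}$.

Raising $\phi(x)$ by an integer $k$ is injective and increases the energy by at most $4k$. It increases $Y_x$ by $k(1-|B|^{-1})$. Choose $k=(a-2\tau+2\gamma)\log L/(4\beta)+O(1)$. The Gibbs property gives $\mu(\widetilde Y\ge a)\ge L^{\tau-a-3\gamma-o(1)}$, which proves \eqref{eq:one}.
\end{proof}

\section{The homogeneous lower bound}\label{sec:hom}

\subsection{A finite-volume criterion}
For a height function $\phi$, let $A=\{\phi\le0\}$ and $B^\circ=\ii{1,L-1}^2$. Let $z_1,\dots,z_4$ be the corners of $B$, and set
\[
W(\phi)=\exp\bigl\{u|A\cap B^\circ|-c_2|E(A\cap B)|\bigr\}.
\]

\begin{lemma}\label{lem:crit}
Let $u\ge0$. Sample a gradient field from $\mu$, and let $\phi$ be any measurable choice of integer height function with this gradient. Then
\[
L^2\,\F(u)\ge\mu[\log W(\phi)]-\sum_{i=1}^4\mu\bigl[|\phi(z_i)|\bigr]-4.
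\]
\end{lemma}

\begin{proof}
Let $\hat\mu$ be the $\sigma$-finite measure on height functions given by $\mu$ and the counting measure for $\phi(0)$. It is invariant under lattice symmetries. For $\mathbf k\in\Z^4$ and $m\ge1$, put
\[
U=W\,\mathbf 1\{\phi(z_i)=k_i\text{ for all }i\}\,\mathbf 1\{\textstyle\max_B|\phi|\le m\}.
\]
If $R$ is a rectangle made of blocks of side $L$, let $U_R$ be the product of the copies of $U$ obtained by reflecting $B$ successively onto these blocks.

Double $R$ by the reflection $\theta$ in one of its sides. The weight $U_R$ prescribes the height of a vertex of that side, and conditioning $\hat\mu$ on this height gives a copy of $\mu$. So \eqref{eq:RP} yields $\hat\mu[U_{R\cup\theta R}]\ge\hat\mu[U_R]^2$. For $N=2^iL$ and $R=\ii{0,N}^2$, we get
\[
\hat\mu[U]^{N^2/L^2}\le\hat\mu[U_R].
\]

Every edge of $R$ belongs to at least one block. By \eqref{eq:pen}, $U_R$ is therefore at most the weight in \eqref{eq:rep} for $\Lambda=\Lambda_{N-1}$. On its support, $\phi(0)$ is prescribed and the heights on the boundary of $\Lambda_{N-1}$ are bounded by $m$. Replacing these heights by zero changes the energy by at most $4Nm$. The Gibbs property gives
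\[
\hat\mu[U_R]\le e^{8\beta Nm}\,\cW_{\Lambda_{N-1}}(u).
\]
Letting $N\to\infty$ shows that $\hat\mu[U]\le e^{L^2\F(u)}$.

Now let $m\to\infty$, multiply by $e^{-\|\mathbf k\|_1}$ and sum over $\mathbf k$. Since $\sum_{k\in\Z}e^{-|k|}\le e$,
\[
\hat\mu\Bigl[We^{-\sum_i|\phi(z_i)|}\Bigr]\le e^{4+L^2\F(u)}.
\]
The left-hand side sums over all height functions with a given gradient. Keep only the chosen one and apply Jensen's inequality.
\end{proof}

\subsection{Choice of the localization height}

\begin{proposition}\label{prop:hom}
For every $\beta>0$, we have $\F(u)\ge u^{\nu+o(1)}$ as $u\to0+$.
\end{proposition}

\begin{proof}
Set
\[
a=\min_{0<s\le3/2}\Bigl(\frac2s+\tau s\Bigr)=\begin{cases}4/3+3\tau/2,&\tau\le8/9,\\2\sqrt{2\tau},&\tau>8/9.\end{cases}
\]
By Lemma~\ref{lem:g} we have $\tau<2$. Hence $a\ge2\sqrt{2\tau}\ge2\tau$ and $2+\tau-a=2/\nu>0$.

Let $n=a\log L/(4\beta)$, and choose the height function for which $n-1<\bar\phi\le n$. Then
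\[
\{Y_x\le-n\}\subset\{\phi(x)\le0\}\subset\{Y_x\le1-n\}.
\]
Apply Proposition~\ref{prop:peak} to $-\phi$, with the minimizing $s$, for which $\tau s^2-sa=-2$. We obtain
\[
\mu\bigl[|A\cap B^\circ|\bigr]\ge L^{2/\nu-o(1)},\qquad\mu\bigl[|E(A\cap B)|\bigr]\le L^{o(1)},\qquad\mu\bigl[|\phi(z_i)|\bigr]\le C\log L.
\]
None of these quantities depends on $u$. By Lemma~\ref{lem:crit},
\[
L^2\,\F(u)\ge uL^{2/\nu-o(1)}-L^{o(1)}.
\]
For fixed $\eps>0$ and $L=\lceil u^{-\nu/2-\eps}\rceil$, the right-hand side exceeds $1$ when $u$ is small.
\end{proof}

\section{The effect of disorder and completion of the proof}\label{sec:dis}

Throughout this section $u\in(0,1]$, and $\av\cdot_\Lambda$ denotes expectation under the homogeneous wetting measure. For an edge $e=\{x,y\}$, write $\delta_e=\delta_x\delta_y$. We also set $Q_K=\ii{-K,K}^2$ and $e_0=\{(0,0),(1,0)\}$.

The wetting measure is log-supermodular, and it remains so after reweighting by $\prod_xw_x^{\delta_x}$ with $w_x>0$. Conditioning on contacts at given sites amounts to removing those sites from $\Lambda$. By FKG, increasing functions of $\delta$ are therefore positively correlated. Their expectations increase with $u$, with $w$ and with the set of imposed contacts, and they decrease with $\Lambda$. We refer to these facts as \emph{monotonicity}.

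In particular, the law of $\delta$ converges as $\Lambda\uparrow\Z^2$ to a limit $\av\cdot_\infty$, which is invariant under lattice symmetries. Define
\[
\rho=\rho(u)=\av{\delta_0}_\infty,\qquad q=q(u)=\av{\delta_{e_0}}_\infty.
\]
By monotonicity, the mean numbers of contacts and of contact edges in $\Lambda_N$ are $(\rho+o(1))N^2$ and $(2q+o(1))N^2$.

\subsection{Densities of contacts and of contact pairs}
Let $x$ be a site whose neighbors all lie in $\Lambda$. Put $a_x=\min_{y\sim x}\phi(y)$ and $\cN_x=\sum_{e\ni x}\delta_e$. Let $p_x$ be the conditional probability of $\{\delta_x=1\}$ given all other heights. Comparing the heights $0$ and $a_x$ at $x$ gives
\begin{equation}\label{eq:px}
p_x\le Ce^{-4\beta a_x}.
\end{equation}

\begin{lemma}\label{lem:local}
If $G\ge0$ is an increasing function of $(\delta_y)_{y\ne x}$ and $n\ge0$ is an integer, then
\[
\av{G\delta_x\mathbf 1_{\{a_x\le n\}}}_\Lambda\le Ce^{2\beta n}\av{G\cN_x}_\Lambda,\qquad
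\av{Gp_x^2\mathbf 1_{\{a_x\ge n\}}}_\Lambda\le Ce^{-2\beta n}\av{G\cN_x}_\Lambda.
\]
\end{lemma}

\begin{proof}
Suppose that $\phi(x)=0$ and $\phi(y)=k$ for a neighbor $y$. Lowering $\phi(y)$ to $0$ increases the energy by at most $3k-k$. It decreases neither $G$ nor the contact reward. Summing over $y$, we get
\[
\av{G\delta_x\mathbf 1_{\{a_x=k\}}}_\Lambda\le e^{2\beta k}\av{G\cN_x}_\Lambda.
\]
The sum over $k\le n$ gives the first bound. For the second, replace one factor $p_x$ by $\delta_x$, bound the other by \eqref{eq:px}, and sum over $k\ge n$.
\end{proof}

\begin{lemma}\label{lem:dens}
For $u\in(0,1]$, we have $0<\F(u)\le u\rho$, $\;cu\rho\le q\le Cu\rho$ and $\rho\le Cu^2$.
\end{lemma}

\begin{proof}
Positivity follows from Proposition~\ref{prop:hom}. Let $\mathbf E'$ denote expectation under the tilted measure of Lemma~\ref{lem:wall} in $\Lambda_N$. Then $1/\cW_{\Lambda_N}(u)=\mathbf E'[e^{-u|A|+\Hb(A)}]$. Jensen's inequality and \eqref{eq:pen} give $\F(u)\le u\rho-2c_1q$. Hence $\F(u)\le u\rho$ and $q\le Cu\rho$.

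Next let $A'=\{x\in\Lambda_N:\phi(x)\le1\}$. Shifting all heights in $\Lambda_N$ by one changes the energy by at most $4N$, so
\[
\mathbf E'\bigl[e^{u|A'\setminus A|-\Hb(A')+\Hb(A)}\bigr]\le e^{4\beta N}.
\]
By Jensen's inequality and \eqref{eq:pen}, $u\,\mathbf E'|A'\setminus A|\le c_2\mathbf E'|E(A')|+4\beta N$. Under the wetting measure, changing the height of one site by one changes the weight by a bounded factor. Therefore $\mathbf E'|A'\setminus A|\ge c\,\mathbf E'|A|$ and $\mathbf E'|E(A')|\le C\,\mathbf E'|E(A)|$. Letting $N\to\infty$ gives $u\rho\le Cq$.

Finally, \eqref{eq:px} and Lemma~\ref{lem:local} give $\rho\le Ce^{2\beta n}q+Ce^{-4\beta n}$ for all $n\ge0$. Optimizing over $n$ yields $\rho\le Cq^{2/3}\le C(u\rho)^{2/3}$, that is, $\rho\le Cu^2$.
\end{proof}

\begin{lemma}[Clusters of contact pairs]\label{lem:cluster}
There is $C_0<\infty$ with the following property. For every $K\ge1$ there are arbitrarily small $u>0$ such that
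\[
\sum_{e\in E(Q_K)}\av{\delta_e\delta_{e_0}}_\infty\le C_0\,q.
\]
\end{lemma}

\begin{proof}
Let $\cN(R)=\sum_{e\in E(R)}\delta_e$ and $t=c_1/2$. By \eqref{eq:rep}, \eqref{eq:pen} and the Cauchy--Schwarz inequality,
\[
\cW_\Lambda(u)\,\av{e^{t\cN(\Lambda)}}_\Lambda\le\cW_\Lambda(2u)^{1/2}\,\mathbf E_\Lambda\bigl[e^{c_1|E(A)|-\Hb(A)}\bigr]^{1/2}\le\cW_\Lambda(2u)^{1/2}.
\]
Let $r=4K+1$, and pack $\Lambda_N$ with disjoint translates of $Q_{2K}$. By monotonicity,
\[
\av{e^{t\cN(\Lambda_N)}}_{\Lambda_N}\ge\av{e^{t\cN(Q_{2K})}}_\infty^{\lfloor N/r\rfloor^2}.
\]
Hence $\log\av{e^{t\cN(Q_{2K})}}_\infty\le r^2\F(2u)$. When $u$ is so small that $r^2\F(2u)\le1$, translation invariance gives
\[
|Q_K|\sum_{e\in E(Q_K)}\av{\delta_e\delta_{e_0}}_\infty\le\av{\cN(Q_{2K})^2}_\infty\le\frac2{t^2}\av{e^{t\cN(Q_{2K})}-1}_\infty\le\frac{4r^2}{t^2}\,\F(2u).
\]
Note that $r^2\le4|Q_K|$. By Proposition~\ref{prop:hom}, $\F(u)\ge u^{320}$ for small $u$. So there are arbitrarily small $u$ with $\F(2u)\le2^{321}\F(u)$. For these, $\F(2u)\le Cq$ by Lemma~\ref{lem:dens}.
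\end{proof}

\subsection{The size-biased disorder}
Define a joint law $\tP_\Lambda$ of $(\phi,\xi)$ as follows. Sample $\phi$ from the homogeneous wetting measure. Given $\phi$, the $\xi_y$ are independent, with density $\xi_y^{\delta_y}$ with respect to their original law. Set
\[
M_x=\tP_\Lambda\bigl(\delta_x=1\mid\xi_y,\ y\ne x\bigr).
\]
By Bayes' formula, $M_x$ is the contact probability at $x$ in the model with weight $1$ at $x$ and weights $\xi_y$ elsewhere. It is therefore increasing in $\xi$ and in $u$, and decreasing in $\Lambda$.

The size-biased law of $\xi_y$ stochastically dominates the original one. So $\tE_\Lambda[M_x\mid\phi]$ is an increasing function of $(\delta_y)_{y\ne x}$. By monotonicity, both
\[
\Theta_\Lambda(x)=\tE_\Lambda[M_x\mid\delta_x=1]=\frac{\tE_\Lambda[M_x^2]}{\av{\delta_x}_\Lambda}\qquad\text{and}\qquad\Xi_\Lambda=\tE_\Lambda[M_0\mid\delta_{e_0}=1]
\]
increase with $u$ and decrease with $\Lambda$. Let $\Theta(u)$ and $\Xi(u)$ be their limits as $\Lambda\uparrow\Z^2$.

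\begin{lemma}\label{lem:Xi}
$\Xi(u)\to0$ as $u\to0+$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$. By Lemma~\ref{lem:dens}, there are $u_0$ and $K\ge1$ such that $\av{\delta_0}_{Q_K}\le\eps^2$ at parameter $u_0$. Let $M^*$ be the function $M_0$ for this box and this parameter. Then $M_0\le M^*$ whenever $u\le u_0$ and $\Lambda\supset Q_K$. By stochastic domination, $\E M^*\le\tE_{Q_K}M^*\le\eps^2$, where the middle term is taken at $u_0$. Thus $\P(M^*>\eps)\le\eps$.

Let $\Q$ be the law of $(\xi_y)_{y\in Q_K}$ under $\tP_\Lambda(\,\cdot\mid\delta_{e_0}=1)$, where $\Lambda\supset Q_{K+1}$. Reveal these variables one at a time. The conditional density of $\xi_y$ is $1+\hat p_y(\xi_y-1)$, where $\hat p_y$ is the conditional probability of a contact at $y$. Its relative entropy is at most $\hat p_y^2\Var\xi_0$. For $y\notin e_0$, the variable $\hat p_y$ is a conditional expectation of $p_y$. Use the chain rule, Jensen's inequality, and Lemma~\ref{lem:local} with $G=\delta_{e_0}$ and $n=0$. They bound the relative entropy of $\Q$ with respect to $\P$ by
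\[
\Var\xi_0\Bigl(2+\sum_{y\in Q_K\setminus e_0}\frac{\av{\delta_{e_0}p_y^2}_\Lambda}{\av{\delta_{e_0}}_\Lambda}\Bigr)\le C+C\sum_{e\in E(Q_{K+1})}\frac{\av{\delta_e\delta_{e_0}}_\Lambda}{\av{\delta_{e_0}}_\Lambda}.
\]
By Lemma~\ref{lem:cluster}, for some $u\le u_0$ and all large $\Lambda$ this is at most a constant $C_1$ which does not depend on $\eps$. The entropy inequality gives $\Q(M^*>\eps)\le(C_1+\log2)/\log(1/\eps)$. Therefore
\[
\Xi(u)\le\eps+\frac{C_1+\log2}{\log(1/\eps)}.
\]
Since $\Xi$ is non-decreasing, this bound holds for all smaller $u$ as well.
\end{proof}

\begin{proposition}\label{prop:Theta}
$\Theta(u)=o(u)$ as $u\to0+$.
\end{proposition}

\begin{proof}
We have $M_0=\tE_\Lambda[p_0\mid\xi_y,\ y\ne0]$. Splitting according to the value of $a_0$,
\[
\tE_\Lambda[M_0^2]=\tE_\Lambda[M_0p_0]\le\tE_\Lambda\bigl[M_0\delta_0\mathbf 1_{\{a_0\le n\}}\bigr]+\tfrac12\tE_\Lambda[M_0^2]+\tfrac12\av{p_0^2\mathbf 1_{\{a_0>n\}}}_\Lambda.
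\]
Apply Lemma~\ref{lem:local}, with $G=\tE_\Lambda[M_0\mid\phi]$ in the first term and $G=1$ in the last. Letting $\Lambda\uparrow\Z^2$ along the boxes $Q_K$, we obtain
\[
\rho\,\Theta(u)\le Cq\bigl(e^{2\beta n}\Xi(u)+e^{-2\beta n}\bigr).
\]
Optimize over $n$ and use $q\le Cu\rho$. This gives $\Theta(u)\le Cu\sqrt{\Xi(u)}$, and Lemma~\ref{lem:Xi} finishes the proof.
\end{proof}

\subsection{Inserting the disorder}
Set $C_\alpha=\Var\xi_0+2\lambda(\alpha)$. Then
\begin{equation}\label{eq:log}
\E\log\bigl(1+m(\xi_0-1)\bigr)\ge-C_\alpha m^2,\qquad m\in[0,1].
\end{equation}
For $m\le1/2$, this follows from $\log(1+z)\ge z-z^2$ on $[-1/2,\infty)$. For $m>1/2$, concavity bounds the left-hand side below by $m\E\log\xi_0=-m\lambda(\alpha)$.

\begin{proposition}\label{prop:insert}
If $C_\alpha\Theta(u)<\gamma<1$, then $\F(\alpha,u)\ge\F\bigl(u+\log(1-\gamma)\bigr)$.
\end{proposition}

\begin{proof}
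In $\Lambda=\Lambda_N$, start from the weights $w_y=1-\gamma$ and replace them by $\xi_y$, one site at a time. Consider the step at $x$, and let $S$ be the set of sites already treated. Let $m=m(\xi_S)$ be the contact probability at $x$ for the current weights, with $w_x$ set equal to $1$. The partition function is proportional to $1+m(w_x-1)$. By \eqref{eq:log}, this step changes the expected logarithm of the partition function by
\begin{equation}\label{eq:step}
\E\log\bigl(1+m(\xi_x-1)\bigr)-\E\log(1-\gamma m)\ge\gamma\,\E m-C_\alpha\E m^2.
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
\E m^2\le\Theta_\Lambda(x)\,\E m.
\end{equation}
Let $\bar m=\tP_\Lambda(\delta_x=1\mid\xi_S)$. This is the analogue of $m$ with $1-\gamma$ replaced by $1$, so $m\le\bar m$ and $\bar m$ increases in $\xi_S$. Put
\[
\bar Z=\Bigl\langle\delta_x\prod_{y\in S}\xi_y^{\delta_y}\Bigr\rangle_\Lambda,\qquad d\Q=\frac{\bar Z}{\E\bar Z}\,d\P.
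\]
Then $\Q$ is the law of $\xi_S$ under $\tP_\Lambda(\,\cdot\mid\delta_x=1)$. The mixed second derivatives of $\log\bar Z$ in the variables $\log\xi_y$ are covariances of contact indicators. They are non-negative, so $\Q$ satisfies the FKG inequality. Next,
\[
\frac m{\bar Z}=\frac{\av{\delta_x\prod_{y\ne x}w_y^{\delta_y}}_\Lambda}{\bar Z}\cdot\frac1{\av{\prod_{y\ne x}w_y^{\delta_y}}_\Lambda}.
\]
The first factor is the mean of the decreasing function $\prod_{y\notin S\cup\{x\}}(1-\gamma)^{\delta_y}$, in the model with weights $\xi_S$ and an imposed contact at $x$. Thus both factors decrease in $\xi_S$. By FKG,
\[
\E m^2\le\E[m\bar m]=\E[\bar Z]\;\Q\bigl[\bar m\cdot m/\bar Z\bigr]\le\Q[\bar m]\;\E m.
\]
By conditional Jensen's inequality, $\Q[\bar m]=\tE_\Lambda[\bar m^2]/\av{\delta_x}_\Lambda\le\Theta_\Lambda(x)$. This proves \eqref{eq:claim}.

Choose $K$ with $C_\alpha\Theta_{Q_K}(0)\le\gamma$. Whenever $x+Q_K\subset\Lambda$, we have $\Theta_\Lambda(x)\le\Theta_{Q_K}(0)$, and so \eqref{eq:step} is non-negative. At the other $O(KN)$ sites it is at least $-C_\alpha$. Sum over $x$, divide by $N^2$ and let $N\to\infty$.
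\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:insert} with $\gamma=C_\alpha\Theta(u)+u^2$, which is $o(u)$ by Proposition~\ref{prop:Theta}. Together with $\F(\alpha,u)\le\F(u)$, this proves the two inequalities in (ii). Part (iii) then follows from Proposition~\ref{prop:hom} and Lemma~\ref{lem:dens}. By convexity,
\[
0\le\F(u)-\F(\alpha,u)\le\eps(u)\,\F(2u)=o(u^3),
\]
which completes (ii).

Finally, $\F(\alpha,u)\le\F(u)\le0$ for $u\le0$ by Lemma~\ref{lem:wall}, while $\F(\alpha,u)>0$ for all small $u>0$ by (iii). This proves (i).
\end{proof}

\end{document}
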